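\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\wdim}{\operatorname{w.dim}}
\newcommand{\ho}{\mathbin{\widehat{\otimes}}}
\newcommand{\Lo}{\otimes^{\mathbf{L}}}
\newcommand{\ac}{\mathrm{ac}}

\begin{document}
\title[Weak dimension of a Stein algebra]{The weak global dimension of the ring of holomorphic functions on a Stein manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Stein manifold of dimension $n\geq2$. We prove that the ring $\cO(X)$, with its topology forgotten, has weak global dimension $2n-2$. For $n\geq3$ this ring is not coherent, and the value exceeds the weak dimension $n$ of the Fr\'{e}chet algebra $\cO(X)$. The proof shows that the module of Hilbert space valued holomorphic functions becomes flat after derived base change to any valuation ring. As an application, the inner rank of a holomorphic matrix is bounded in terms of its rank and $n$ only.
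\end{abstract}
\maketitle

\section{Introduction}

The algebra $\cO(X)$ of holomorphic functions on an $n$-dimensional Stein manifold $X$ carries two homology theories. One is the topological homology of J. L. Taylor \cite{Tay} and A. Ya. Helemskii \cite{Hel}, where the modules are Fr\'{e}chet spaces and the tensor products are completed. The other is the ordinary homological algebra of the ring $\cO(X)$. A basic invariant in both theories is the weak global dimension, that is, the supremum of the flat dimensions of all modules.

On the topological side this invariant is known. Taylor \cite{Tay} resolved the diagonal of a domain of holomorphy $U$ by the Koszul complex, and deduced that $\C[z_1,\ldots,z_n]\rightarrow\cO(U)$ is a localization. The diagonal of any Stein manifold has a resolution of length $n$ by vector bundles, and the weak dimension of the Fr\'{e}chet algebra $\cO(X)$ equals $n$ by results of M. Putinar and A. Yu. Pirkovskii (see \cite[Section 3]{Pir}).

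Much less is known about the weak global dimension $\wdim\cO(X)$ of the abstract ring. If $n=1$, then finitely generated ideals are principal (O. Helmer \cite{Helm} for the plane), and $\wdim\cO(X)=1$. If $n=2$, then second syzygy sheaves are locally free, so O. Forster's results \cite{For} show that $\cO(X)$ is coherent and $\wdim\cO(X)=2$. For $n\geq3$ the relations among finitely many functions may require an unbounded number of local generators. This is the failure of uniform coherence in the sense of J.-P. Soublin \cite{Sou}, which also affects infinite powers and ultrapowers of regular rings (see \cite{Gla}, \cite{JL}). Resolutions by coherent sheaves then cease to be resolutions by flat modules. As far as we know, it has been open whether $\wdim\cO(X)$ is finite for even one $X$ of dimension at least three, including $\C^3$. Finiteness is known for some other large rings, such as the perfections of affine algebras in characteristic $p$ \cite{Asg}, \cite[Section 11]{BS}, but the proofs depend on the Frobenius map.

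In this paper we solve the problem for all Stein manifolds. Our main result (Theorem \ref{thMain}) is the formula
\[
\wdim\cO(X)=2n-2,\qquad n\geq2.
\]
Taylor's resolution of the diagonal reduces the upper bound to the modules $\cO(X,H)$ of functions with values in a Hilbert space $H$. We show that they have flat dimension at most $n-2$. The key step (Theorem \ref{thVal}) is that $\cO(X,H)$ becomes flat after derived base change to an arbitrary valuation ring.

Testing homological statements on valuation rings is an idea familiar from \cite{BS}, and we first prove vanishing up to arbitrarily small elements, as in almost ring theory \cite{GR}. In place of the Frobenius map we use approximate roots of ideals, obtained from multiplier ideals and $L^2$ extension as in J.-P. Demailly's approximation theorem \cite{Dem}. The blow-ups of these roots are controlled by Skoda complexes \cite[9.6]{Laz} in Section \ref{secMod}. The roots are accurate only at valuations where all functions vary slowly, and in Section \ref{secSlow} we find such a valuation near any given one. The derivations of $\cO(X,H)$ make it a crystal in the sense of \cite{Gro2}, which carries the conclusion back to the given valuation in Section \ref{secVal}. The main result is proved in Section \ref{secMain}, and the analytic estimates are collected in the Appendix.

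In Section \ref{secApp} we give two applications. The countable power of the ring of convergent power series in $n\geq2$ variables has weak dimension $2n-2$. Moreover, a holomorphic matrix of rank $r$ on $X$, of any size, factors through a free module whose rank depends only on $n$ and $r$.

\section{Preliminaries}

Manifolds are second countable and of pure dimension, but not necessarily connected. Hilbert spaces are separable, and $H_1\otimes H_2$ is their Hilbert tensor product. The other tensor products are algebraic, except for the projective one $\ho$. Complexes are indexed homologically. The Euclidean norm of a finite tuple $J$ of functions is $|J|$. We write $\phi\lesssim\psi$ if, outside a nowhere dense analytic set, $\phi\leq C\psi$ with $C$ uniform on compact sets.

\subsection{Valuation rings}

A valuation ring $V$ has weak dimension at most one. Its flat modules are the torsion-free ones, and its finitely presented modules are direct sums of cyclic ones. We write $T[a]$ for the kernel of $a$ on a module $T$.

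\begin{lemma}\label{lemLayer}
Let $V$ be a valuation ring with algebraically closed fraction field, and let $T$ be a torsion $V$-module. Suppose that
\begin{enumerate}
\item $T_{\fP}=\fP T_{\fP}$ for every prime $\fP$;
\item if $a\neq0$ is a nonunit and $\fP=\sqrt{aV}$, then $\fP\cdot T_{\fP}[a]=0$.
\end{enumerate}
Then $T=0$.
\end{lemma}

\begin{proof}
Let $0\neq x\in T$. After localizing, we can assume that the radical of the annihilator of $x$ is the maximal ideal. By (1), $x=b^2y$ for a nonunit $b\neq0$. A power of $b$ kills $x$, so a power of $b$ kills $y$. By (2), $cby=0$ for some $c\notin\sqrt{bV}$. But $c$ divides $b$, whence $x=0$, a contradiction.
\end{proof}

\subsection{Coherent sheaves}\label{subCoh}

We use Cartan's theorems and the principalization of coherent ideals \cite{BM} freely. A closed submanifold of codimension $m$ in a Stein manifold has a resolution of length $m$ by direct summands of free sheaves of finite rank \cite{For}, \cite[Section 3]{Pir}. Section spaces of coherent sheaves are nuclear Fr\'{e}chet spaces. Exact sequences of them remain exact after applying $\ho E$ with $E$ a Fr\'{e}chet space, and $\cO(X)\ho E=\cO(X,E)$ (see \cite{Gro}, \cite{EP}).

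In particular, let $\mathcal{I}$ be a coherent ideal. Then $\Gamma(\mathcal{I})\ho H$ consists of those $m\in\cO(X,H)$ for which $\ell(m)\in\Gamma(\mathcal{I})$ for all $\ell\in H'$. Locally such an $m$ equals $\sum g_im_i$, where the $g_i$ generate $\mathcal{I}$ and the $m_i$ are holomorphic. If $\mathcal{I}$ is the multiplier ideal of $\varphi$, the condition therefore says that $\|m\|^2e^{-\varphi}$ is locally integrable.

\begin{lemma}\label{lemRed}
Let $\mathcal{I}$ be generated by entire functions $g_\lambda$ on $\C^d$ depending holomorphically on a point $\lambda$ of a Fr\'{e}chet space. There are $\lambda_0,\ldots,\lambda_d$ such that $\|m\|\lesssim\max_j|g_{\lambda_j}|$ for every $m\in\Gamma(\mathcal{I})\ho H$.
\end{lemma}

\begin{proof}
Assume $\mathcal{I}\neq0$. On a principalization the $g_\lambda$ generate a line bundle. By Baire's theorem we can choose $\lambda_j$ so that the corresponding section vanishes identically on no component of the common zero set of the preceding ones. After $d+1$ steps there are no common zeros.
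\end{proof}

\subsection{Non-archimedean fields}\label{subNA}

A \emph{valued field} will mean an algebraically closed field $K\supset\C$, complete for a nontrivial non-archimedean absolute value that is trivial on $\C$. We put $v=-\log|\cdot|$, and denote the valuation ring and its maximal ideal by $K^\circ$ and $K^{\circ\circ}$. Elements $g_i$ of absolute value one in an extension of $K$ are \emph{independent over} $K$ if their residues are algebraically independent over the residue field of $K$. The completed algebraic closure of $K(g)$ is denoted by $K(g)^{\ac}$. A derivation $\delta$ is \emph{contracting} if $|\delta x|\leq|x|$ for all $x$.

\begin{lemma}\label{lemDer}
If $g_1,\ldots,g_m$ are independent over $K$, then the derivations $\partial/\partial g_i$ extend to contracting $K$-derivations of $K(g)^{\ac}$.
\end{lemma}

\begin{proof}
They are contracting for the Gauss norm, hence on the completion of $K(g)$. In residue characteristic zero a finite extension of a complete field $F$ is an unramified extension followed by totally ramified radical ones. In the unramified case the valuation ring is $F^\circ[y]$, where the minimal polynomial of $y$ has a unit derivative at $y$. Thus $|\delta y|\leq1$, and the value group does not change. In the radical case $y^j=c$, the powers of $y$ form an orthogonal basis and $\delta y/y=\delta c/(jc)$. In both cases $\delta$ remains contracting.
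\end{proof}

We need three standard facts on a strictly affinoid Berkovich space $\cV$ (see \cite[2.4, 4.2]{Ber}, \cite[6.1--6.3]{BGR}). The ground field $E$ is any nontrivially valued complete field in (a), and a valued field in (b) and (c).
\begin{enumerate}
\item[(a)] If $\cV\neq\varnothing$, it has a point with values in a finite extension of $E$.
\item[(b)] Suppose $\cV$ is connected, $c\in E^\times$, and $|a|$ takes values on both sides of $|c|$. Then $a/c$ is independent over $E$ at some point. Indeed, the Gauss point of radius $|c|$ disconnects the line.
\item[(c)] Suppose $\cV$ is smooth of pure dimension $m$ and closed in a unit polydisc. Every function attains its maximum modulus on the Shilov boundary. At each point of that boundary, some $m$ of the coordinates of the polydisc are independent over $E$.
\end{enumerate}

The next lemma links a homomorphism $\zeta:\cO(\C^d)\rightarrow K^\circ$ with ordinary points. We extend $\zeta$ to the localization $S$ at its kernel, and put $v(a)=v(\zeta(a))$ and $v(J)=\min_{a\in J}v(a)$.

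\begin{lemma}\label{lemBS}
Let $J\subset S$ be finite.
\begin{enumerate}
\item If $a\in S$ and $|a|\lesssim|J|$, then $v(a)\geq v(J)$.
\item If $v(J)>0$, then $|J|\rightarrow0$ along a bounded sequence in $\C^d$, which can be chosen outside any given hypersurface.
\end{enumerate}
\end{lemma}

\begin{proof}
After clearing denominators, the Brian\c{c}on--Skoda theorem \cite{BrS} and Theorem B give $a^{j+d}\in(J)^j$ for all $j$. This proves (1). If (2) failed, then $1\lesssim|J|$, contrary to (1).
\end{proof}

\section{The models of the affine space}\label{secMod}

Put $B=\cO(\C^d)$ and $M=\cO(\C^d,H)$. Let $B_N=B[z_1^{1/N}]$ be the ring of entire functions of $\sigma=z_1^{1/N},z_2,\ldots,z_d$. It is free over $B$. Let $Q_N$ be its fraction field, and let $B_\infty$, $Q_\infty$ be the unions over $N$.

\subsection{The modules $\Omega(t)$}

For a finite tuple $t$ in $Q_N$ we put
\[
\Omega(t)=\{g\in Q_N:|g|(1+|t|)^{-l}\in L^2_{\mathrm{loc}}\text{ for some }l\},
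\]
using Lebesgue measure in $\sigma,z_2,\ldots,z_d$. This is a module over $R=B_N[t]$, and it contains $R$. It also contains the Jacobian of any $d$-tuple $x$ in $R$. Indeed, $x$ lifts to a holomorphic map from a modification to $\mathbb{P}^d$, and the pull-back of the Fubini--Study volume form is locally integrable.

The same condition on the norm defines $\Omega(t)_H\subset M\otimes_BQ_N$. For $\Omega=\Omega(t)$, and for similar modules below, we put
\[
T(\Omega)=\operatorname{cone}(M\Lo_B\Omega\rightarrow\Omega_H).
\]
Its homology consists of the cokernel and the kernel of $M\otimes_B\Omega\rightarrow\Omega_H$, and of the modules $\Tor_i^B(M,\Omega)$, $i\geq1$.

\begin{definition}
A \emph{model} is a ring $R=B_N[t]$ with an element $0\neq b\in R$ such that
\begin{enumerate}
\item $R[1/b]=B_N[1/c]$ for some $c\in B_N$;
\item $b\,\Omega(t)\subset R$;
\item $b$ annihilates the homology of $T(\Omega(t))$.
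\end{enumerate}
\end{definition}

The pair $(B,1)$, with $t$ empty, is a model.

\subsection{Two operations on models}

\begin{lemma}\label{lemCover}
If $(B_N[t],b)$ is a model and $N$ divides $N'$, then $(B_{N'}[t],b\sigma)$ is a model, where $\sigma=z_1^{1/N}$.
\end{lemma}

\begin{proof}
Let $\sigma=\tau^m$ with $m=N'/N$, and let $\Omega$, $\Omega'$ be the two modules. By averaging over the deck group, $\sum_{j<m}g_j\tau^j$ lies in $\Omega'$ if and only if each $g_j|\tau|^{j+1-m}$ satisfies the integrability condition that defines $\Omega$. Hence
\[
\sigma\,(\Omega\otimes_{B_N}B_{N'})\subset\Omega'\subset\Omega\otimes_{B_N}B_{N'},
\]
and likewise for $H$-valued functions. Thus multiplication by $b\sigma$ on $T(\Omega')$ factors through multiplication by $b$ on $T(\Omega)^m$. The other two conditions are clear.
\end{proof}

\begin{lemma}\label{lemBlow}
Let $(R,b)$ be a model and $q_0,\ldots,q_r\in R$, $q_0\neq0$. Then $R'=R[q_1/q_0,\ldots,q_r/q_0]$ with $b'=(bq_0^r)^{r+1}$ is a model.
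\end{lemma}

\begin{proof}
Let $\Omega_j$ consist of the $g$ with $|g||q|^{-j}(1+|t|)^{-l}\in L^2_{\mathrm{loc}}$ for some $l$. Then $\Omega_0=\Omega(t)$, and the module $\Omega'$ of $R'$ is the increasing union of the $q_0^{-j}\Omega_j$. For $j\geq r$ the linear resolution of the $(j-r)$-th power of the irrelevant ideal gives an exact sequence on $\mathbb{P}^r$,
\[
0\rightarrow\cO^{\beta_r}\rightarrow\cO(1)^{\beta_{r-1}}\rightarrow\cdots\rightarrow\cO(r)^{\beta_0}\rightarrow\cO(j)\rightarrow0.
\]
Write $(1,t)$ and $q$ over common denominators, and let $\mathfrak{a}$ and $\mathfrak{q}$ be the ideals of their numerators. Up to these denominators, $\Omega_j$ is the union over $l$ of the sections of the multiplier ideals $\mathcal{J}(\mathfrak{a}^l\mathfrak{q}^j)$.

Pull the sequence back to a principalization $Y$ of $\mathfrak{a}\mathfrak{q}$, and twist it by $K_Y\otimes\mathfrak{a}^l\cO_Y$. The higher direct images of all its terms vanish by the local vanishing theorem (see \cite[9.4]{Laz}, and \cite{Nak} for the analytic case). We obtain the exact sequence of $R$-modules
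\begin{equation}\label{eqSk}
0\rightarrow\Omega_0^{\beta_r}\rightarrow\cdots\rightarrow\Omega_r^{\beta_0}\rightarrow\Omega_j\rightarrow0,
\end{equation}
whose last map is given by the monomials in $q$ of degree $j-r$. By Subsection \ref{subCoh} its $H$-valued version is exact too.

It follows that $q_0^r\Omega'\subset R'\Omega_0$, which gives condition (2). For $i\leq r$ we have $q_0^r\Omega_0\subset\Omega_i\subset\Omega_0$, so $bq_0^r$ kills the homology of $T(\Omega_i)$. By (\ref{eqSk}), $b'$ kills the homology of every $T(\Omega_j)$, and hence that of $T(\Omega')$. Finally, $R'[1/b']=R[1/(bq_0)]$ gives (1).
\end{proof}

\section{The slow points}\label{secSlow}

Throughout this section we fix a valued field $K$, a homomorphism $w:B\rightarrow K^\circ$ with $w(z_1)=0$, and a nonzero $\pi\in K^{\circ\circ}$. Put $\eta=v(\pi)$.

\subsection{The points near $w$}

Let $K_0=K(g_0)^{\ac}$ with $g_0$ independent over $K$. Put $u_1=\pi g_0$, and fix compatible roots of $u_1$. A \emph{point} is a tuple $\zeta=(u_2,\ldots,u_d)$ of elements of $K'^{\circ\circ}$, where $K'\supset K_0$ is a valued field. It defines a homomorphism
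\begin{equation}\label{eqTay}
B\rightarrow K'^\circ,\qquad a(\zeta)=\sum_\alpha w(\partial^\alpha a)\,u^\alpha/\alpha!,
\end{equation}
which extends to $B_\infty$ by means of the chosen roots. Note that $v(z_1)=\eta$ at every point. Let $S_\zeta$ be the localization of $B_\infty$ at the kernel, and put
\[
O_\zeta=\{a\in S_\zeta:|a(\zeta)|\leq1\}.
\]
A tangent vector $Z=\sum c_j\partial/\partial z_j$, $c_j\in K'$, maps $S_\zeta$ to $K'$. We put $\|Z\|=\max|c_j|$. A contracting $K$-derivation $\delta$ of $K'$ gives the tangent vector $Z_\delta$ with $c_j=\delta(u_j)$. By the chain rule,
\begin{equation}\label{eqZ}
Z_\delta a=\delta(a(\zeta)),\qquad|Z_\delta a|\leq|a(\zeta)|,\qquad\|Z_\delta\|\leq1.
\end{equation}

\begin{definition}
Let $\lambda$ be a positive integer. A \emph{marked model} of rank $k$ and cost at most $\lambda$ is a model $(R,b)$, a point $\zeta$ and a tuple $f=(f_1,\ldots,f_k)$ in $R$ such that
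\begin{enumerate}
\item $R[1/b]\subset S_\zeta$, $R\subset O_\zeta$ and $v(b(\zeta))\leq\lambda\eta$;
\item $g_0,f_1(\zeta),\ldots,f_k(\zeta)$ are independent over $K$.
\end{enumerate}
It is \emph{rational} if $\zeta$ has coordinates in $E=K(g_0,f(\zeta))^{\ac}$.
\end{definition}

Let $r\in|K^\times|$ satisfy $\max_j|u_j|\leq r<1$. By (\ref{eqTay}), $B_N$ maps to the Tate algebra of the $(d-1)$-dimensional polydisc of radius $r$ over $E$. Adjoin variables $t$ of norm at most one, and factor out the relations of $R=B_N[t]$ and the equations $f=f(\zeta)$. The result is a strictly $E$-affinoid algebra. We denote by $\cV_r$ the connected component of $\zeta$ in its Berkovich spectrum, and by $\|\cdot\|_r$ the supremum norm on $\cV_r$. Since $R[1/b]=B_N[1/c]$, the part of $\cV_r$ where $b\neq0$ is an analytic domain in the subspace $\{c\neq0,\ f=f(\zeta)\}$ of the polydisc.

Apply \ref{subNA}(a) to the subdomain $|b|\geq|\pi|^\lambda$. We see that $\zeta$ can be moved within $\cV_r$ so that the marked model becomes rational, with the same bound on its cost.

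For $I\subset\{2,\ldots,d\}$ with $d-1-k$ elements, let $\Delta_I$ be the Jacobian of $(\sigma,f,z_I)$. Then $b\Delta_I\in R$. For a rational marked model, Lemma \ref{lemDer} and (\ref{eqZ}) provide tangent vectors $Z_1,\ldots,Z_k$ of norm at most one, which kill $z_1$ and are dual to $df_1,\ldots,df_k$. By the Cauchy--Binet formula,
\begin{equation}\label{eqCB}
k\leq d-1\qquad\text{and}\qquad\max_I|\Delta_I(\zeta)|\geq1.
\end{equation}
In particular, the rank of every marked model is at most $d-1$.

If $\Delta_I(\zeta)\neq0$, let $D_0',\ldots,D_k'$ and $D_j$, $j\in I$, be the commuting meromorphic vector fields dual to $dz_1/z_1$, $df_1,\ldots,df_k$ and $dz_j$, $j\in I$.

\begin{definition}
A marked model is \emph{$\varepsilon$-slow} if, for some $I$, we have $|\Delta_I(\zeta)|\geq1$ and
\[
|(Da)(\zeta)|\leq e^\varepsilon|a(\zeta)|
\]
for each of these $d$ vector fields $D$ and all $a\in B_\infty$. The inequality then holds for all $a\in S_\zeta$.
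\end{definition}

At a slow point every finite set of functions is nearly principal on a model of small cost. The following statement is proved in the Appendix. Put $C=3(d+1)^2$.

\begin{proposition}\label{propRoot}
For every $L<\infty$ there is $\varepsilon>0$ with the following property. Let $(R,b,\zeta,f)$ be an $\varepsilon$-slow marked model of cost at most $\lambda$, and let $J\subset B_\infty$ be finite with $v(J)\leq L$ at $\zeta$. Then there are a marked model $(R',b',\zeta,f)$ with $R'=B_{N'}[t']$, an integer $s\geq1$, and $q,e\in R'$ such that $h=(q/e)^s$ satisfies
\[
|J|\lesssim|h|(1+|t'|)^l\quad\text{for some }l.
\]
In particular, $b'J/h\subset R'$. Moreover, if $a\in J$ and $v(a)=v(J)$, then $b'$, $q$, $e$ and $a'=b'a/h$ have valuations at most $C\lambda\eta$ at $\zeta$.
\end{proposition}

\subsection{The marked models of maximal rank}

\begin{lemma}\label{lemMax}
Suppose that there is no marked model of rank $k+1$ and cost at most $10\lambda$. Let $(R,b,\zeta,f)$ be a marked model of rank $k$ and cost at most $\lambda$. There is $I$ such that the following hold for every $r$.
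\begin{enumerate}
\item If $a\in R$ and $v(a)\leq\lambda\eta$ at some point of $\cV_r$, then $|a|$ is constant on $\cV_r$.
\item On $\cV_r$ the function $|\Delta_I|$ is constant, $|\Delta_I|\geq1$, and $\|D_j\|\leq1$ for $j\in I$.
\item $\|D_ja\|_r\leq r^{-1}\|a\|_r$ for $j\in I$ and $a\in R[1/(b^2\Delta_I)]$.
\end{enumerate}
Consequently, if $a\in R$ and $v(a(\zeta))\leq\lambda\eta$, then
\begin{equation}\label{eqFlat}
|Za|\leq\|Z\|\,|a(\zeta)|
\end{equation}
for every tangent vector $Z$ at $\zeta$ that kills $z_1$ and $f$.
\end{lemma}

\begin{proof}
(1) We treat $a=b$ first, and then a general $a$. Suppose that $|a|$ is not constant. By \ref{subNA}(b), there are a rational number $0<\gamma\leq2\lambda$ and a point of $\cV_r$ at which $a/z_1^\gamma$ is independent over $E$. At this point $v(b)\leq2\lambda\eta$, either because $a=b$ or because $|b|$ is already known to be constant. Use Lemma \ref{lemCover} to adjoin $z_1^\gamma$, and then Lemma \ref{lemBlow} with $q_0=z_1^\gamma$, $q_1=a$. With $f_{k+1}=a/z_1^\gamma$ we get a marked model of rank $k+1$ and cost at most $10\lambda$, a contradiction.

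(2) Choose an $E$-valued point in one of the $\cV_r$, and choose $I$ with $|\Delta_I|$ maximal there. The spaces $\cV_r$ increase with $r$. By (\ref{eqCB}) and (1), $|b\Delta_I|$ is constant on each of them. For another set $I'$, one of $b\Delta_{I'}$ and $b(\Delta_{I'}+\Delta_I)$ has the same modulus as $b\Delta_I$ at the chosen point, hence everywhere. Thus $|\Delta_{I'}|\leq|\Delta_I|$ on $\cV_r$. By Cramer's rule $\|D_j\|\leq1$.

(3) Now $\cV_r$ is smooth of dimension $m=d-1-k$. We can assume that $\|D_ja\|_r>0$. Take $\rho\in K$ with $|\rho|=r$, and a Shilov point where $|D_ja|$ is maximal. No $t_i$ is independent over $E$ at this point, for otherwise $f_{k+1}=t_i$ would raise the rank. By \ref{subNA}(c), there are $m$ functions $g_l=u_{i_l}/\rho$ independent over $E$ there.

Apply \ref{subNA}(a) to the fibre of $\{|D_ja|\geq\|D_ja\|_r\}$ over the Gauss point of $g$. It yields a point $\zeta'$ with values in $E(g)^{\ac}$ at which $|D_ja|$ is still maximal. The derivations $\partial/\partial g_l$ give tangent vectors $Z_1,\ldots,Z_m$ at $\zeta'$. They form a basis of the vectors that kill $z_1$ and $f$, and $D_j=\sum_l\rho^{-1}(D_jz_{i_l})Z_l$. By (2) and (\ref{eqZ}), $|D_ja(\zeta')|\leq r^{-1}|a(\zeta')|$.

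Finally, $Z=\sum_{j\in I}(Zz_j)D_j$, so (\ref{eqFlat}) follows from (1) and (3) as $r\rightarrow1$.
\end{proof}

\subsection{The existence of a slow point}

Put $\Lambda=10C$.

\begin{proposition}\label{propSlow}
There is a $0$-slow marked model of cost at most $\Lambda^d$.
\end{proposition}

\begin{proof}
Let $k$ be the largest integer for which there is a marked model of rank $k$ and cost at most $\Lambda^k$. It exists, because $(B,1)$ has rank $0$ and cost $1$, and ranks are less than $d$. Choose such a marked model $(R,b,\xi,f)$ that is rational. Lemma \ref{lemMax} applies with $\lambda=C\Lambda^k$, and we take $I$ from it.

Iterate (3) and let $r\rightarrow1$. For all multi-indices $\beta$ on $I$ we obtain
\[
|D^\beta a(\xi)|\leq1\quad(a\in R),\qquad|D^\beta a(\xi)|\leq|a(\xi)|\quad(a=b,\ b\Delta_I).
\]
Take $\rho\in K$ with $0<|\rho|=r<1$, and variables $y_j$, $j\in I$, with $y/\rho$ independent over $E$. The formula
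\[
a(\xi_r)=\sum_\beta D^\beta a(\xi)\,y^\beta/\beta!
\]
for $a=z_2,\ldots,z_d$ defines a point $\xi_r$ with values in $E(y/\rho)^{\ac}$. By the chain rule the same formula holds for all $a$ in $B_\infty$ and in $R$. Thus $(R,b,\xi_r,f)$ is a marked model of cost at most $\Lambda^k$, and at $\xi_r$ we have $|\Delta_I|\geq1$ and $\|D_j\|\leq1$.

By Lemma \ref{lemDer}, the derivations $g_0\partial/\partial g_0$, $\partial/\partial f_i$ and $\rho\,\partial/\partial y_j$ are contracting. The tangent vectors of the last group are the $\rho D_j$. If $Z_0,\ldots,Z_k$ are the tangent vectors of the others, then
\begin{equation}\label{eqBase}
D_i'=Z_i-\sum_{j\in I}(Z_iz_j)D_j.
\end{equation}
Hence the marked model at $\xi_r$ is $(-\log r)$-slow.

We claim that $|D_ja(\xi)|\leq|a(\xi)|$ for all $a\in B_\infty$ and $j\in I$. Put $c_\beta=D^\beta a(\xi)/\beta!$. We can assume that some $c_\beta\neq0$. Then $v(a(\xi_r))$ stays bounded as $r\rightarrow1$, so for $r$ close to $1$ Proposition \ref{propRoot} applies at $\xi_r$ with $J=\{a\}$. It gives
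\[
a=(q/e)^s\,a'/b'.
\]
The inequality (\ref{eqFlat}) for the new marked model applies to each of $q,e,a',b'$. Adding logarithmic derivatives, we get $|D_ja(\xi_r)|\leq|a(\xi_r)|$. This means that
\[
|c_\beta|r^{|\beta|-1}\leq\max_\gamma|c_\gamma|r^{|\gamma|}\qquad(\beta\neq0).
\]
Since $r<1$, the maximum on the right is $|c_0|$. The case $|\beta|=1$ is our claim.

The formula (\ref{eqBase}) also holds at $\xi$, with the contracting derivations of $E$. Together with the claim, it shows that $(R,b,\xi,f)$ is $0$-slow.
\end{proof}

\section{The valuative flatness of $\cO(X,H)$}\label{secVal}

Let $H=H_1\otimes H_2$, and let $\Sigma$ be the set of all functionals $\ell_1\otimes\ell_2$ on $H$. If $H_2=\C$, then $\Sigma=H'$. Every $\ell\in\Sigma$ is a module map from $H$-valued functions to scalar ones. Since $\Sigma$ spans a dense subspace of $H'$, Lemma \ref{lemRed} gives for each $H$-valued entire function $m$ finitely many $\ell_j\in\Sigma$ with
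\begin{equation}\label{eqCont}
\|m\|\lesssim\max_j|\ell_j(m)|.
\end{equation}
An element of a tensor product is called \emph{null} if it is killed by $\ell\otimes1$ for all $\ell\in\Sigma$.

\subsection{The vanishing at a slow point}

Let $\xi$ be the point from Proposition \ref{propSlow}, and put $O=O_\xi$ and $\mu=3C\Lambda^d$. The integer $\mu$ depends only on $d$. If $a,a'\in O$, $v(a)<\infty$ and $v(a)\leq v(a')$, then $a$ divides $a'$ in $O$.

\begin{lemma}\label{lemAtSlow}
Let $N$ be an $O$-module killed by a power of $z_1$. Then $z_1^{2\mu}$ annihilates $\Tor_i^B(M,N)$ for $i\geq1$, and all null elements of $M\otimes_BN$.
\end{lemma}

\begin{proof}
Every finitely generated $B$-submodule $P\subset O$ lies in one generated by $J/a$, where $J\subset B_\infty$ is finite, $a\in J$ and $v(a)=v(J)<\infty$. Apply Proposition \ref{propRoot}, and put $\Omega=\Omega(t')$. Then $a'P\subset R'$, so the map $a'b'^2:P\rightarrow O$ factors as
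\[
P\xrightarrow{a'}\Omega\xrightarrow{b'}\Omega\xrightarrow{b'}R'\subset O.
\]
The middle arrow is zero on the homology of $T(\Omega)$. Hence $z_1^\mu$ kills $\Tor_i^B(M,O)$ for $i\geq1$, and it kills the kernel of $M\otimes_BO\rightarrow M\otimes_BQ_\infty$.

The ring $O/z_1^lO$ is a quotient of the valuation ring of the residue field of $S_\xi$. Therefore $N$ is a filtered colimit of direct sums of modules $O/cO$ with $v(c)<\infty$. The long exact sequences for these modules give the first assertion.

Next, let $m\in M\otimes_BO$, $c\in O$ and $v(c)<\infty$. We claim that
\begin{equation}\label{eqDiv}
\ell(m)\in cO\text{ for all }\ell\in\Sigma\quad\Longrightarrow\quad z_1^{2\mu}m\in c\,(M\otimes_BO).
\end{equation}
Write the image of $m/c$ in $M\otimes_BQ_\infty$ as $m_0/a$, with $m_0\in M\otimes_BB_\infty$, $a\in B_\infty$ and $v(a)<\infty$. Let $J$ consist of $a$ and the functions $\ell_j(m_0)$ from (\ref{eqCont}). Then $v(J)=v(a)$, and Proposition \ref{propRoot} gives $m_0/h\in\Omega(t')_H$. By the definition of a model, $a'b'm_0/a=b'^2m_0/h$ lies in the image of $M\otimes_BR'$. So $z_1^\mu m/c$ lies in the image of $M\otimes_BO$. Since $z_1^\mu$ kills the kernel, (\ref{eqDiv}) follows.

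Now let $x=\sum_{j=1}^rm_j\otimes n_j$ be null, where $m_j\in M\otimes_BO$ and $n_j\in N$. We use induction on $r$. If all $v(\ell(m_j))$ are infinite, then (\ref{eqDiv}) with $c$ a high power of $z_1$ gives $z_1^{2\mu}x=0$. Otherwise the minimum of $v(\ell(m_j))$ is attained, by (\ref{eqCont}) and Lemma \ref{lemBS}, say at $c=\ell_1(m_1)$. Put $c_j=\ell_1(m_j)/c\in O$ and $n=\sum_jc_jn_j$. Then
\[
x=m_1\otimes n+\sum_{j\geq2}(m_j-c_jm_1)\otimes n_j,\qquad cn=(\ell_1\otimes1)x=0.
\]
Thus $m_1\otimes n$ is null, and by (\ref{eqDiv}) it is killed by $z_1^{2\mu}$. The remaining sum is null and shorter.
\end{proof}

\subsection{The vanishing at an arbitrary point}

From now on $X$ is a Stein manifold, $A=\cO(X)$ and $M_H=\cO(X,H)$.

\begin{proposition}\label{propAlmost}
Let $K$ be a valued field, $A\rightarrow K^\circ$ a homomorphism, and $N$ a $K^\circ$-module killed by a nonzero element. Then $K^{\circ\circ}$ annihilates $\Tor_i^A(M_H,N)$ for $i\geq1$, and all null elements of $M_H\otimes_AN$.
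\end{proposition}

\begin{proof}
Embed $X$ as a closed submanifold of the hyperplane $z_1=0$ in some $\C^d$. The finite resolution of $A$ over $B$ stays exact after $\ho H$, so $M\Lo_BA=M_H$. It is thus enough to prove the statement for $M$ and the induced map $w:B\rightarrow K^\circ$.

Fix $\pi$ as in Section \ref{secSlow}. Let $\xi$ be the slow point, with values in $K'$, and put $N'=N\otimes_{K^\circ}K'^\circ$. This is a $B$-module in two ways, through $w$ and through $\xi$. For large $l$ it is a module over $D=B[U_1,\ldots,U_d]/(U)^l$, where $B$ acts through $w$ and $U_j$ acts as $u_j$. The two $B$-structures come from the inclusion $\iota:B\rightarrow D$ and from the Taylor map $\tau(a)=\sum\partial^\alpha a\,U^\alpha/\alpha!$. These differ by an automorphism of $D$, so $D$ is free over $B$ for both. The $D$-linear map
\[
M\otimes_{B,\tau}D\rightarrow M\otimes_{B,\iota}D,\qquad m\otimes1\mapsto\sum_\alpha\partial^\alpha m\otimes U^\alpha/\alpha!,
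\]
is the identity on the graded pieces of the $U$-adic filtration. Hence it is an isomorphism, and it commutes with every $\ell\in\Sigma$. Therefore
\[
M\Lo_{B,\xi}N'\cong M\Lo_{B,w}N'
\]
over $K'^\circ$, and null elements correspond to null elements. By Lemma \ref{lemAtSlow} and the faithful flatness of $K'^\circ$ over $K^\circ$, the element $\pi^{2\mu}$ kills all the modules and elements in question. Since $\mu$ does not depend on $\pi$, the result follows.
\end{proof}

\begin{theorem}\label{thVal}
Let $A\rightarrow V$ be a homomorphism to a valuation ring, and put $L_H=M_H\otimes_AV$.
\begin{enumerate}
\item $\Tor_i^A(M_H,V)=0$ for $i\geq1$, and $L_H$ is flat over $V$.
\item The product map $L_{H_1}\otimes_VL_{H_2}\rightarrow L_{H_1\otimes H_2}$ is injective with flat cokernel.
\end{enumerate}
\end{theorem}

\begin{proof}
By faithful flatness we can assume that the fraction field of $V$ is algebraically closed. We use Proposition \ref{propAlmost} in two cases.

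(a) Let $\kappa$ be a field over $A$. Take a valued field $K\supset\kappa$ whose absolute value is trivial on $\kappa$, and $N=K^\circ/\pi K^\circ$ with $0\neq\pi\in K^{\circ\circ}$. It follows that $\Tor_i^A(M_H,\kappa)=0$ for $i\geq1$, and that $M_H\otimes_A\kappa$ has no nonzero null elements.

(b) Let $a\neq0$ be a nonunit of $V$ and $\fP=\sqrt{aV}$. The completion of $V_{\fP}/\bigcap_ja^jV_{\fP}$ is the valuation ring of a valued field. So for each $V_{\fP}/aV_{\fP}$-module $N$, the ideal $\fP$ kills $\Tor_i^A(M_H,N)$ for $i\geq1$, and the null elements of $M_H\otimes_AN$.

We now apply Lemma \ref{lemLayer} three times. When checking its conditions at a prime $\fP$, we replace $V$ by $V_{\fP}$ and denote the residue field by $\kappa$.

Let $T=\Tor_i^A(M_H,V)$ with $i\geq1$. It is a torsion module by (a). The module $T\otimes_V\kappa$ embeds in $\Tor_i^A(M_H,\kappa)=0$, and $T[a]$ is a quotient of $\Tor_{i+1}^A(M_H,V/aV)$. Hence $T=0$.

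Let $T$ be the torsion submodule of $L_H$. Again $T[a]$ is a quotient of $\Tor_1^A(M_H,V/aV)$. A torsion element is null, so by (a) it lies in $\fP L_H$, and hence in $\fP T$. Thus $T=0$, which proves (1).

The map in (2) is injective over the fraction field by (a), hence injective by (1). Let $T$ be the torsion submodule of its cokernel. Then $T[a]$ is the kernel of the product map modulo $a$. An element of this kernel is killed by all $\ell_1\otimes\ell_2$. By (b), applied first to $H_1$ and then to $H_2$, it is killed by $\fP^2=\fP$.

It remains to check that $T=\fP T$. Let $x\in L_{H_1\otimes H_2}$ represent an element of $T$. The bilinear form $x(\ell,\ell')=(\ell\otimes\ell')x$ has finite rank. Choose an invertible matrix $\Gamma=(x(\ell_i,\ell_j'))$ over $V$ of the largest possible size, which may be zero. Put
\[
x'=x-\sum_{i,j}(\Gamma^{-1})_{ji}\;x(\cdot,\ell_j')\otimes x(\ell_i,\cdot).
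\]
Then $x'$ represents the same element of $T$. Each $x'(\ell,\ell')$ is a bordered minor divided by $\det\Gamma$, so it lies in $\fP$. By (a), $x'\in\fP L_{H_1\otimes H_2}$, and its class lies in $\fP T$. Hence $T=0$.
\end{proof}

\section{The weak dimension of $\cO(X)$}\label{secMain}

\subsection{The descent from valuation rings}

Let $n=\dim X$. A valuation ring $V$ over $A$ is called \emph{generic} if the nonzerodivisors of $A$ have nonzero images in $V$. In this case the fraction field of $V$ is flat over $A$, because the total ring of fractions of $A$ is von Neumann regular. An ultraproduct of generic valuation rings is again a generic valuation ring.

\begin{lemma}\label{lemDesc}
Let $G$ be a complex of $A$-modules in nonnegative degrees, and let $m\geq0$. If $H_j(G\Lo_AV)=0$ for all $j>m$ and all generic $V$, then $H_j(G)=0$ for $j>m$.
\end{lemma}

\begin{proof}
We can assume that $G$ consists of free modules. It is then a directed union of finite free subcomplexes. We claim that each such subcomplex $F$ lies in another one, $F'$, for which the maps $H_j(F\otimes V)\rightarrow H_j(F'\otimes V)$ vanish for all $j>m$ and all generic $V$.

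Otherwise, choose for each $F'\supset F$ a ring $V_{F'}$ and a cycle of $F\otimes V_{F'}$ of degree greater than $m$ that does not bound in $F'\otimes V_{F'}$. Form the ultraproduct $V$ along an ultrafilter containing all tails. We obtain a cycle of $F\otimes V$ that bounds in no $F'\otimes V$. This contradicts the hypothesis.

Starting with any $F^0$, use the claim to construct a chain $F^0\subset\cdots\subset F^{2n+1}$. Let $p:Y\rightarrow X$ be a smooth proper modification on which all ideals of minors of the differentials become locally principal. The differentials are then locally diagonalizable, so the homology sheaves $\mathcal{H}_j(p^*F^i)$ are locally direct sums of sheaves $\cO/a\cO$. Their stalks embed in the products of their localizations at primes of height one. The corresponding local rings are generic valuation rings. Hence all maps $\mathcal{H}_j(p^*F^i)\rightarrow\mathcal{H}_j(p^*F^{i+1})$ with $j>m$ vanish.

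Since $Rp_*\cO_Y=\cO_X$, Theorem B identifies $H_j(F^i)$ with the hypercohomology of $p^*F^i$. Thus $H_j(F^i)$ has a natural filtration whose quotients are subquotients of $H^l(Y,\mathcal{H}_{j+l}(p^*F^i))$, $0\leq l\leq2n$. For $j>m$ each map of the chain raises this filtration. Therefore $H_j(F^0)\rightarrow H_j(F^{2n+1})$ is zero.
\end{proof}

\subsection{The upper bound}

Let $E$ be a Fr\'{e}chet space. Consider the images $H_1\subset E$ of the operators $\ell^2\rightarrow E$ that send the $j$-th basis vector to $\lambda_je_j$, where $\lambda\in\ell^2$ and $(e_j)$ is bounded. They form a directed family of Hilbert spaces. By Grothendieck's series expansion in projective tensor products \cite{Gro}, every element of $\cO(X)\ho E\ho H$ equals $\sum\lambda_j^2f_j\otimes e_j\otimes h_j$ with $\lambda\in\ell^2$ and bounded sequences $f_j$, $e_j$, $h_j$. Hence
\begin{equation}\label{eqUn}
\cO(X,E)=\bigcup_{H_1}M_{H_1},\qquad\cO(X,E)\ho H=\bigcup_{H_1}M_{H_1\otimes H}.
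\end{equation}

Let $P$ be a finitely presented $A$-module. It is the Fr\'{e}chet module of sections of a coherent sheaf $\mathcal{P}$. Tensor the resolution of the diagonal of $X\times X$ with the pull-back of $\mathcal{P}$ from the second factor. The result is exact, because the diagonal is flat over that factor. Taking sections, we obtain Taylor's resolution
\begin{equation}\label{eqRes}
0\rightarrow P_n\rightarrow\cdots\rightarrow P_0\rightarrow P\rightarrow0
\end{equation}
by nuclear Fr\'{e}chet $A$-modules, in which each $P_i$ is a direct summand of $\cO(X,P^{r_i})$.

\begin{proposition}\label{propFd}
If $n\geq2$, then $\cO(X,E)$ has flat dimension at most $n-2$ over $A$ for every Fr\'{e}chet space $E$.
\end{proposition}

\begin{proof}
By (\ref{eqUn}) it suffices to treat $M_H$. For a Fr\'{e}chet $A$-module $P$ put
\[
G(P)=\operatorname{cone}(P\Lo_AM_H\rightarrow P\ho H).
\]
Let $V$ be a generic valuation ring. By Theorem \ref{thVal} and (\ref{eqUn}), $G(\cO(X,E))\Lo_AV$ is a flat $V$-module placed in degree zero. The same holds for direct summands of $\cO(X,E)$.

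Now let $P$ be finitely presented. The sequence (\ref{eqRes}) stays exact after $\ho H$, so $G(P)\Lo_AV$ has Tor-amplitude in $[0,n]$. Its homology thus vanishes above degree $n$ and is torsion-free in degree $n$. But the fraction field of $V$ is flat over $A$, so over that field $G(P)$ has homology only in degrees $0$ and $1$. Since $n\geq2$, the homology in degree $n$ vanishes too.

By Lemma \ref{lemDesc}, $H_j(G(P))=0$ for $j\geq n$. For $j\geq2$ this module is $\Tor_{j-1}^A(P,M_H)$. Hence $\Tor_i^A(P,M_H)=0$ for all $i\geq n-1$.
\end{proof}

\subsection{The lower bound}

Let $\mathcal{R}=\C\{z_1,\ldots,z_n\}$, with maximal ideal $\mathfrak{m}$, and let $\Pi=\mathcal{R}^{\mathbb{N}}$. The construction below uses syzygies in general position, as in W. Bruns \cite{Bru}.

\begin{lemma}\label{lemLow}
Let $n\geq3$. There are $\Pi$-modules $P$, $L$ and positive integers $N_k$ with the following property. If the $k$-th component of $q=(q_1,\ldots,q_n)\in\Pi^n$ is a system of parameters in $\mathfrak{m}^{N_k}$ for every $k$, then $\Tor_{2n-2}^\Pi(P,L/qL)\neq0$.
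\end{lemma}

\begin{proof}
Let $E_k$ be the cokernel of the map $\mathcal{R}^k\rightarrow\mathcal{R}^{k+n-1}$ given by multiplication of polynomials in $y$ by $z_1+z_2y+\cdots+z_ny^{n-1}$. It is locally free of rank $n-1$ off the origin, it has depth $n-1$, and it needs $k+n-1$ generators.

Suppose that a module of positive depth is locally free of rank $r$ off the origin. Then $r+n$ general functionals embed it in $\mathcal{R}^{r+n}$ as a subbundle off the origin. The cokernel has rank $n$, and the depth drops by at most one. Doing this $n-1$ times, we get exact sequences
\[
0\rightarrow E_k\rightarrow F_{n-2}\rightarrow\cdots\rightarrow F_0\rightarrow P_k\rightarrow0.
\]
Here the $F_i$ are free of ranks independent of $k$, and $P_k$ is locally free off the origin. For some $N_k$, multiplication by every element of $\mathfrak{m}^{N_k}$ on $P_k$ lifts to $F_0$.

Put $P=\prod P_k$ and $L=\prod\mathcal{R}^{k+n-1}$. The products of the $F_i$ begin a free resolution of $P$. Therefore
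\[
\Tor_{n-2}^\Pi(P,L)=\operatorname{coker}\Big(\big(\textstyle\prod E_k\big)\otimes_\Pi L\rightarrow\prod E_k^{\,k+n-1}\Big).
\]
The element whose $k$-th component lists the generators of $E_k$ is not in the image, since otherwise the $E_k$ would have boundedly many generators. So this module is nonzero.

Each $q_j$ acts on $P$ through a free module, so it kills $\Tor_i^\Pi(P,-)$ for $i\geq1$. The sequence $q$ is regular on $L$. Putting $L_j=L/(q_1,\ldots,q_j)L$, we get surjections $\Tor_{i+1}^\Pi(P,L_{j+1})\rightarrow\Tor_i^\Pi(P,L_j)$ for $i\geq1$. Thus $\Tor_{2n-2}^\Pi(P,L_n)$ maps onto $\Tor_{n-2}^\Pi(P,L)$.
\end{proof}

\subsection{The main result}

\begin{theorem}\label{thMain}
If $X$ is a Stein manifold of dimension $n\geq2$, then $\wdim\cO(X)=2n-2$.
\end{theorem}

\begin{proof}
By (\ref{eqRes}) and Proposition \ref{propFd}, every finitely presented $A$-module has flat dimension at most $n+(n-2)$. Every module is a filtered colimit of these, so $\wdim A\leq2n-2$.

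If $n=2$, the residue field of a point has nonzero $\Tor_2$ with itself. Let $n\geq3$, and take an infinite closed discrete set $\{p_k\}\subset X$. By Theorem A and Baire's theorem, we can choose $q_1,\ldots,q_n\in A$ successively so that they vanish to order at least $N_k$ at each $p_k$, and their common zero set $Z$ is discrete.

The ring $\Pi'=\prod_{p\in Z}\cO_{X,p}$ has $\Pi$ as a direct factor. The Koszul complexes of $q$ over $A$ and over $\Pi'$ both resolve the ring $A/qA=\Pi'/q\Pi'$. Hence $\Pi'\Lo_AN\cong N$ for every module $N$ over this ring. With $P$ and $L$ from Lemma \ref{lemLow}, it follows that
\[
\Tor_{2n-2}^A(P,L/qL)=\Tor_{2n-2}^\Pi(P,L/qL)\neq0.\qedhere
\]
\end{proof}

In particular, the bound in Proposition \ref{propFd} is attained for $E=\ell^2$.

\section{Applications to infinite powers and the inner rank}\label{secApp}

\begin{corollary}
If $n\geq2$, then $\wdim\C\{z_1,\ldots,z_n\}^{\mathbb{N}}=2n-2$.
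\end{corollary}

\begin{proof}
This ring is the filtered colimit of the rings $\cO(X)$, where $X$ runs over the countable disjoint unions of balls centred at the origin. Theorem \ref{thMain} gives the upper bound. The lower bound is Lemma \ref{lemLow} for $n\geq3$, and comes from the residue field of one factor for $n=2$.
\end{proof}

The \emph{inner rank} of a matrix over a ring is the least rank of a free module through which it factors. Over a factorial domain, matrices of rank one have inner rank one \cite[Appendix]{ABI}. In three variables the two ranks already differ \cite{DS}: the skew $3\times3$ matrix in $z_1,z_2,z_3$ has rank two and inner rank three. The gap turns out to be bounded.

\begin{corollary}
For all $n$ and $r$ there is $\rho=\rho(n,r)$ with the following property. If a matrix of holomorphic functions on an $n$-dimensional Stein manifold has rank at most $r$ at every point, then its inner rank is at most $\rho$.
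\end{corollary}

\begin{proof}
Suppose that such matrices $a_k$ on $X_k$ have unbounded inner ranks. Put $X=\bigsqcup X_k$ and $H=\ell^2$, and regard $(a_k)$ as an element $a\in M_{H\otimes H}$. Let $G$ be the cone of $M_H\Lo_AM_H\rightarrow M_{H\otimes H}$. On each component of $X$ choose a nonzero minor of the largest size. These minors form a nonzerodivisor $h\in A$, and by Cramer's rule $ha=0$ in $H_0(G)$.

By Theorem \ref{thVal}, the complex $G\Lo_AA/hA\Lo_AV$ is concentrated in degree zero for every generic $V$. Lemma \ref{lemDesc} gives $H_1(G\Lo_AA/hA)=0$, so $h$ is injective on $H_0(G)$. Hence $a$ is a finite sum $\sum m_i\otimes m_i'$. The number of its terms bounds the inner ranks of all $a_k$, a contradiction.
\end{proof}

\textbf{The concluding remark.} The proof gives no explicit value of $\rho(n,r)$, since the passage to valuation rings uses compactness. It would be interesting to find $\rho(3,2)$.

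\section{Appendix: The approximate roots}

Here we prove Proposition \ref{propRoot}. Choose an integer $s\geq\max(1,L/\eta)$, and put $\varepsilon=\eta/(2sd)$. By one application of Lemma \ref{lemCover}, we can assume that $J\subset B_N$, $N\geq2s$ and $v(b)\leq2\lambda\eta$. All valuations are taken at $\zeta$. Then
\begin{equation}\label{eqSmall}
s\,(v(\sigma)+d\varepsilon)\leq\eta.
\end{equation}
Put $x=(\sigma,f,z_I)$, $\Delta=\Delta_I$ and $e=b\Delta\in R$. Since $|\Delta(\zeta)|\geq1$, we have $v(e)\leq v(b)$. Choose $c\in B_N$ with $R[1/b]=B_N[1/c]$ and $cx\subset B_N$. Let
\[
\psi=|J|^{-2/s}(1+|x|^2)^{-d-1},\qquad\mathcal{G}=\{g\in Q_N:|g|^2\psi\in L^1_{\mathrm{loc}}\}.
\]
Then $\mathcal{G}\subset\Omega(t)$. Moreover, $c^{d+1}\mathcal{G}$ is the space of sections of the multiplier ideal of
\[
\tfrac{2}{s}\log|J|+(d+1)\log(|c|^2+|cx|^2).
\]
By Lemma \ref{lemRed} there is a tuple $g=(g^{(0)},\ldots,g^{(d)})$ in $\mathcal{G}$ such that $|g'|\lesssim|g|$ for all $g'\in\mathcal{G}$. Put $q_i=bg^{(i)}\in R$. In particular, $g^{(i)}\in B_N[1/c]$.

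\subsection{The global inequality}

We use the extension theorem of T. Ohsawa \cite{Ohs} in the case of a point. Let $U$ be a Stein manifold, $x:U\rightarrow\C^d$ a holomorphic map that is locally biholomorphic at $p$, and $\varphi$ a plurisubharmonic function with $\varphi(p)>-\infty$. Then there is a holomorphic $d$-form $\omega$ with $\omega(p)=dx_1\wedge\cdots\wedge dx_d$ and
\[
\int_U|\omega|^2e^{-\varphi}(1+|x-x(p)|^2)^{-d-1}\leq C_d\,e^{-\varphi(p)}.
\]
Take $U=\{c\neq0,\ \Delta\neq0\}$ and $\varphi=\frac{2}{s}\log|J|$. For each $p\in U$ with $J(p)\neq0$ we obtain a holomorphic function $g_p$ on $U$ such that
\[
g_p(p)=\Delta(p),\qquad\int_U|g_p|^2\psi\leq C_d'\,|J(p)|^{-2/s}(1+|x(p)|^2)^{d+1}.
\]
The function $c^{d+1}g_p$ is locally square integrable on $\C^d$, hence entire. So $g_p\in\mathcal{G}$. By the uniform boundedness principle, the constants in $|g'|\lesssim|g|$ are uniform over the unit ball of the Hilbert space $\{g'\in\mathcal{G}:\int|g'|^2\psi<\infty\}$. Evaluating $g_p$ at $p$ and multiplying by $|b|$, we conclude that
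\begin{equation}\label{eqGlob}
|e|\,|J|^{1/s}\lesssim|(q_0,\ldots,q_d)|\,(1+|t|)^l\quad\text{for some }l.
\end{equation}

\subsection{The estimate at the slow point}

We show that each component $\gamma$ of $g$ satisfies
\begin{equation}\label{eqLoc}
v(\gamma\sigma/\Delta)\geq v(J)/s-d\varepsilon.
\end{equation}
We can assume that $v(\gamma)<\infty$. Fix $\delta>0$, put $L'=v(c)+v(J)$, and choose an integer $m$ with $2m\delta>L'+3\delta$. Let $\mathcal{A}\subset B_N$ consist of $c$, the coordinates $\sigma,z_2,\ldots,z_d$, and the components of $cx$ and $J$. In this subsection $D^\beta$ is a monomial in all $d$ vector fields. By slowness, $v(D^\beta a)\geq v(a)-|\beta|\varepsilon$.

Apply Lemma \ref{lemBS}(2) to $z_1$ and to finitely many functions $\phi^iz_1^{-j}$ of positive valuation. Here $\phi$ runs over $1/c$, $\Delta/(\gamma\sigma)$ and the $D^\beta a$ with $a\in\mathcal{A}$, $|\beta|\leq m$, and $j\eta/i$ is a suitable lower bound for $v(\phi)$. We get a bounded sequence of points $p\in U$, along which $\tau=|z_1(p)|^{1/\eta}$ is positive and tends to $0$, such that
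\begin{gather*}
|D^\beta a(p)|\leq\tau^{\min(v(a),L')-|\beta|\varepsilon-\delta}\qquad(a\in\mathcal{A},\ |\beta|\leq m),\\
|c(p)|\geq\tau^{v(c)+\delta},\qquad|(\gamma\sigma/\Delta)(p)|\geq\tau^{v(\gamma\sigma/\Delta)+\delta}.
\end{gather*}
Below, the constants in $O(\cdot)$ do not depend on $p$.

Let $\Phi(y)$ be the Taylor polynomial of degree $m$ of the inverse of the local coordinate system $(\log z_1,f,z_I)$ centred at $p$. Its coefficients are the $D^\beta(\sigma,z_2,\ldots,z_d)(p)/\beta!$, and $\det\Phi'(0)=\pm\sigma(p)/(N\Delta(p))$. The ball $|y|\leq\tau^{\varepsilon+2\delta}$ is mapped by $\Phi$ into a fixed compact set. For $a\in\mathcal{A}$, the Taylor coefficients of $a\circ\Phi$ up to order $m$ are the $D^\beta a(p)/\beta!$. On the smaller ball $\mathbb{B}=\{|y|\leq\tau^{\varepsilon+4\delta}\}$, Cauchy's estimates bound the remainder by $O(\tau^{2m\delta})$. Therefore
\[
a\circ\Phi=a(p)+O\big(\tau^{\min(v(a),L')+3\delta}\big)\quad\text{on }\mathbb{B}.
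\]
For small $\tau$ it follows that, on $\Phi(\mathbb{B})$,
\[
|c|\geq\tfrac12\tau^{v(c)+\delta},\qquad|x|=O(\tau^{-2\delta}),\qquad|J|=O(\tau^{v(J)-\delta}).
\]
In particular, $(\gamma\circ\Phi)\det\Phi'$ is holomorphic on $\mathbb{B}$. By B\'{e}zout's theorem, almost every point has at most $m^d$ preimages under $\Phi$. The mean value inequality and the local integrability of $|\gamma|^2\psi$ now give
\begin{align*}
|(\gamma\sigma/\Delta)(p)|^2\,\tau^{2d(\varepsilon+4\delta)}&\leq O(1)\int_{\Phi(\mathbb{B})}|\gamma|^2\\
&=O\big(\tau^{2(v(J)-\delta)/s-4(d+1)\delta}\big).
\end{align*}
Compare the exponents as $\tau\rightarrow0$, and then let $\delta\rightarrow0$. This proves (\ref{eqLoc}).

\subsection{The end of the proof}

Number the $q_i$ so that $q=q_0$ has the least valuation. Raise (\ref{eqGlob}) to the power $s$ and apply Lemma \ref{lemBS}(1). Since $v(t_i)\geq0$, we get
\[
v(q)\leq v(e)+v(J)/s\leq3\lambda\eta.
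\]
By Lemma \ref{lemBlow}, $R'=R[q_1/q,\ldots,q_d/q]$ with $b'=(bq^d)^{d+1}$ is a model. It is marked by $\zeta$ and $f$, and
\[
v(b')\leq(d+1)(3d+2)\lambda\eta.
\]
For $h=(q/e)^s$, the inequality (\ref{eqGlob}) gives $|J|\lesssim|h|(1+|t'|)^{l}$ with a larger $l$. Hence $J/h\subset\Omega(t')$ and $b'J/h\subset R'$. Finally, (\ref{eqLoc}) and (\ref{eqSmall}) yield
\[
v(h)=s\,v(g^{(0)}/\Delta)\geq v(J)-s\,(v(\sigma)+d\varepsilon)\geq v(J)-\eta.
\]
Thus $v(a')\leq v(b')+\eta\leq C\lambda\eta$, and Proposition \ref{propRoot} is proved. \qed

\begin{thebibliography}{99}
\bibitem{Asg} M. Asgharzadeh, Homological aspects of perfect algebras, arXiv:1005.1462.
\bibitem{ABI} L. L. Avramov, R.-O. Buchweitz, S. Iyengar, Class and rank of differential modules, Invent. Math. 169 (2007), 1--35.
\bibitem{Ber} V. G. Berkovich, Spectral theory and analytic geometry over non-Archimedean fields, Amer. Math. Soc., 1990.
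\bibitem{BS} B. Bhatt, P. Scholze, Projectivity of the Witt vector affine Grassmannian, Invent. Math. 209 (2017), 329--423.
\bibitem{BM} E. Bierstone, P. D. Milman, Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant, Invent. Math. 128 (1997), 207--302.
\bibitem{BGR} S. Bosch, U. G\"{u}ntzer, R. Remmert, Non-Archimedean analysis, Springer, 1984.
\bibitem{BrS} J. Brian\c{c}on, H. Skoda, Sur la cl\^{o}ture int\'{e}grale d'un id\'{e}al de germes de fonctions holomorphes en un point de $\C^n$, C. R. Acad. Sci. Paris 278 (1974), 949--951.
\bibitem{Bru} W. Bruns, ``Jede'' endliche freie Aufl\"{o}sung ist freie Aufl\"{o}sung eines von drei Elementen erzeugten Ideals, J. Algebra 39 (1976), 429--439.
\bibitem{Dem} J.-P. Demailly, Regularization of closed positive currents and intersection theory, J. Algebraic Geom. 1 (1992), 361--409.
\bibitem{DS} W. Dicks, E. D. Sontag, Sylvester domains, J. Pure Appl. Algebra 13 (1978), 243--275.
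\bibitem{EP} J. Eschmeier, M. Putinar, Spectral decompositions and analytic sheaves, Oxford Univ. Press, 1996.
\bibitem{For} O. Forster, Zur Theorie der Steinschen Algebren und Moduln, Math. Z. 97 (1967), 376--405.
\bibitem{GR} O. Gabber, L. Ramero, Almost ring theory, Lecture Notes in Math. 1800, Springer, 2003.
\bibitem{Gla} S. Glaz, Commutative coherent rings, Lecture Notes in Math. 1371, Springer, 1989.
\bibitem{Gro} A. Grothendieck, Produits tensoriels topologiques et espaces nucl\'{e}aires, Mem. Amer. Math. Soc. 16 (1955).
\bibitem{Gro2} A. Grothendieck, Crystals and the de Rham cohomology of schemes, in: Dix expos\'{e}s sur la cohomologie des sch\'{e}mas, North-Holland, 1968, 306--358.
\bibitem{Hel} A. Ya. Helemskii, The homology of Banach and topological algebras, Kluwer, 1989.
\bibitem{Helm} O. Helmer, Divisibility properties of integral functions, Duke Math. J. 6 (1940), 345--356.
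\bibitem{JL} C. U. Jensen, H. Lenzing, Model theoretic algebra, Gordon and Breach, 1989.
\bibitem{Laz} R. Lazarsfeld, Positivity in algebraic geometry II, Springer, 2004.
\bibitem{Nak} N. Nakayama, The lower semi-continuity of the plurigenera of complex varieties, Adv. Stud. Pure Math. 10 (1987), 551--590.
\bibitem{Ohs} T. Ohsawa, On the extension of $L^2$ holomorphic functions II, Publ. Res. Inst. Math. Sci. 24 (1988), 265--275.
\bibitem{Pir} A. Yu. Pirkovskii, Homological dimensions of modules of holomorphic functions on submanifolds of Stein manifolds, arXiv:1201.2828.
\bibitem{Sou} J.-P. Soublin, Anneaux et modules coh\'{e}rents, J. Algebra 15 (1970), 455--472.
\bibitem{Tay} J. L. Taylor, A general framework for a multi-operator functional calculus, Adv. Math. 9 (1972), 183--252.
\end{thebibliography}
\end{document}
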